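\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tor}{Tor}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Multigraded syzygies: a polylogarithmic bound]{Multigraded syzygies of smooth toric varieties:\\ a polylogarithmic bound}
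\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S=k[x_1,\ldots,x_n]$ be the Cox ring of a smooth projective toric variety in characteristic zero, with invariant prime divisors $D_1,\ldots,D_n$, and let $A$ be a divisor. We show that if all the divisors $A\pm tD_i$ are nef for some $t\geq c_p(\log n)^{150}$, then $A$ is projectively normal and satisfies Green's property $N_p$. The constant $c_p$ depends only on $p$. In particular, when the intersection numbers of invariant prime divisors with invariant curves are bounded, the conjectures of Oda and B\o gvad hold for polytopes whose edges have length polylogarithmic in the number of facets. Multigraded regularity gives a bound that is linear in the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective toric variety of dimension $d$, and let $S=k[x_1,\ldots,x_n]$ be its Cox ring, graded by $\Pic(X)\cong\ZZ^r$. An ample class $\alpha$ has a section ring $R=\bigoplus_{\ell\geq0}S_{\ell\alpha}$, which is a finitely generated $\ZZ^n$-graded module over $T=\Sym(S_\alpha)$. The class $\alpha$ satisfies \emph{property $N_p$} if $T\to R$ is surjective and, for $1\leq j\leq p$, the multidegree of every minimal $j$th syzygy of $R$ is the exponent of a monomial in $S_{(j+1)\alpha}$. No lower degree can occur. Property $N_0$ is projective normality, and $N_1$ adds that the ideal of $X$ is generated by quadrics.

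Oda asked whether every ample class satisfies $N_0$, and B\o gvad conjectured quadratic generation (see \cite{O,St}, and \cite{Sm3} for a recent account). Both problems are open. They predict that the positivity needed for linear syzygies does not grow with the size of $X$. Our aim is to show that it grows at most polylogarithmically, when positivity is measured against the degrees of the variables.

We first recall what is known. Sidman, Van Tuyl and Wang \cite{SVW} confine the multidegrees of the syzygies of any finitely generated positively multigraded module to finite sets, by coarsening the grading. For the standard coarsening of $R$, their sets allow a $j$th syzygy in $S_{\ell\alpha}$ whenever $\ell\leq j+\reg(R)$. For small $j$ this can be far from the truth.

\begin{ex}
For $\mathcal{O}(e)$ on $\PP^d$ we have $\reg(R)=d+1-\lceil (d+1)/e\rceil$. In characteristic zero, Green \cite{Gr} showed that $N_e$ holds for every $d$.
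\end{ex}

Hering, Schenck and Smith \cite{HSS} used the multigraded regularity of Maclagan and Smith \cite{MS} to prove that $e\alpha$ satisfies $N_p$ for $e\geq d-1+p$, when $d\geq2$. This extends results for $p\leq1$ in \cite{BGT,EW}. Gubeladze \cite{Gu} proved $N_0$ for polytopes whose edges have length at least $4d(d+1)$. These theorems allow singular varieties, for which $d-1$ is the optimal multiple for $N_0$. Smoothness has been exploited in special cases, recently in dimension three \cite{Od3,Og} and for generalized Bott towers \cite{CLL}.

Our main result (Theorem \ref{thm: main}) has the following consequence in characteristic zero. Suppose that $|D_i\cdot C|\leq a$ for all invariant prime divisors $D_i$ and invariant curves $C$. Then $\alpha$ satisfies $N_p$ as soon as
\[\alpha\cdot C\ \geq\ c_p\,a\,(\log n)^{150}\quad\text{for every invariant curve } C.\]
Thus, if $a$ is bounded and the Picard number is at most polynomial in $d$, the multiple $d-1+p$ can be replaced by a power of $\log d$. Nothing is assumed about the combinatorial type of the fan, and $\alpha$ need not be divisible. We do not settle Oda's conjecture: the factors $a$ and $(\log n)^{150}$ remain. The exponent has not been optimized, and the improvement is an asymptotic one.

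The proof has three parts. We first average over the vertices of the polytope of $\alpha$, using the barycentric coordinates of Wachspress and Warren \cite{Wa}. Smoothness makes these coordinates monomial, and this leads to a sampling estimate and, through a theorem of Reis and Rothvoss \cite{RR}, to a bound on a covering radius. These estimates solve the equation $\deg y=\alpha$ with the exponents $y_i$ only approximately in the required range, which is of no use for dividing a squarefree monomial. The second part (Theorem \ref{thm: exact}) removes the error completely. It follows that a random monomial, on average slightly larger than necessary, has a divisor of degree exactly $\alpha$. In the third part we use such random divisors to fill cycles in the Koszul complex.

In \S 2 we fix notation and list the results that we quote. In \S 3 we state the main theorem and reduce it to the statement on random monomials. The averaging is carried out in \S 4, and the proof is completed in \S 5. Examples are given in \S 6.

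\section{Preliminaries}

Throughout, $n\geq2$. The symbols $C_0,C_1,\ldots$ and the constants implied by $O(\cdot)$ are positive and absolute. Our reference for toric varieties is \cite{CLS}.

\subsection{Degrees and polytopes}
Put $\Lambda=\Pic(X)$ and $a_i=\deg(x_i)=[D_i]$. For $y\in\RR^n$ write $\deg y=\sum y_ia_i$. Let $\cB$ be the set of complements in $[n]$ of the maximal cones of the fan. As $X$ is smooth, $(a_j)_{j\in B}$ is a basis of $\Lambda$ for each $B\in\cB$. For $\delta\in\Lambda_\RR$, let $\delta^B\in\RR^n$ be the unique vector of degree $\delta$ supported on $B$. The class $\delta$ is nef if and only if $\delta^B\geq0$ for all $B$.

\begin{defin}
A class $\alpha\in\Lambda_\RR$ \emph{has margin} $t>0$ if $\alpha+ta_i$ and $\alpha-ta_i$ are nef for each $i$.
\end{defin}

Only one facet of the polytope is moved at a time in this definition. With $v^B=\alpha^B$, the condition reads
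\begin{equation}\label{eq: margin}
|(a_i^B)_j|\leq v^B_j/t\quad\text{for all } i,j,B.
\end{equation}
Taking $i=j$ gives $v_j^B\geq t$ for $j\in B$. So $\alpha$ is ample, and
\[P(\alpha)=\{y\in\RR^n_{\geq0}\mid\deg y=\alpha\}\]
is a simple polytope with vertices $v^B$. For $\lambda>0$, the class $\lambda\alpha$ has margin $\lambda t$.

\subsection{Factors and blocks}
We regard a monomial $x^u$ as a finite set $\Omega$ of \emph{factors}, $u_i$ of which are labeled $x_i$. Every subset of $\Omega$ then has an exponent vector and a degree. Fix an ample $\alpha\in\Lambda$. A \emph{block} is a subset of degree $\alpha$. Let $\cK(\Omega)$ be the simplicial complex whose faces are the sets of pairwise disjoint blocks. Homology is taken with coefficients in $k$.

\begin{lem}\label{lem: tor}
If $\operatorname{char}k=0$ and $\deg u\in\NN\alpha$, then $\tor_j^T(R,k)_u$ is a quotient of $\widetilde H_{j-1}(\cK(\Omega))$.
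\end{lem}

\begin{proof}
Let $G$ be the group of permutations of $\Omega$ that preserve labels. The $G$-orbits of ordered $j$-tuples of disjoint blocks correspond to the ordered $j$-tuples of monomials in $S_\alpha$ whose product divides $x^u$. Hence the $G$-coinvariants of the augmented chain complex of $\cK(\Omega)$ form the degree $u$ part of the Koszul complex $\bigwedge^\bullet S_\alpha\otimes R$. Taking coinvariants is exact in characteristic zero.
\end{proof}

\subsection{Quoted results}
We use the following six results.

\begin{enumerate}
\item[(Q1)] Let $M^e_\nu$ be the complex of pairwise disjoint $e$-subsets of a $\nu$-set. In characteristic zero, $\widetilde H_i(M^e_\nu)=0$ if $i\geq-1$ and $\nu\geq(i+1)(e+1)+e$. This is the squarefree part of Green's vanishing theorem for Veronese modules \cite{Gr}; see also \cite{At,BCR}.

\item[(Q2)] Let $\epsilon_j$ be independent random signs, $\xi_j$ independent bounded random variables that are independent of the signs, and $g_j$ vectors in a finite-dimensional normed space. Let $\psi$ be $1$-Lipschitz with $\psi(0)=0$, and let $F$ be convex and increasing. The symmetrization and contraction inequalities \cite[Chapters 4 and 6]{LT} give
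\[\EE F\Bigl(\tfrac14\sup_{\|\theta\|^*\leq1}\Bigl|\sum_j(\xi_j-\EE\xi_j)\psi(\theta(g_j))\Bigr|\Bigr)\leq\EE F\Bigl(\Bigl\|\sum_j\epsilon_j\xi_jg_j\Bigr\|\Bigr).\]
Moreover, $\EE\|\sum\epsilon_j\xi_jg_j\|\leq M\,\EE\|\sum\epsilon_jg_j\|$ if all $|\xi_j|\leq M$.

\item[(Q3)] (Reis--Rothvoss \cite{RR}.) Let $L\subset\RR^e$ be a lattice of full rank and $K$ a convex body. Then $\mu K+L=\RR^e$ for some
\[\mu\leq O(\log^3 2e)\max_\Pi\bigl(\det(\Pi L)/\vol(\Pi K)\bigr)^{1/\operatorname{rank}\Pi},\]
where $\Pi$ runs over the orthogonal projections onto nonzero subspaces spanned by vectors of the dual lattice $L^*$.

\item[(Q4)] (Bourgain--Milman \cite{BM}.) A symmetric convex body $K\subset\RR^e$ and its polar satisfy $\vol(K)\vol(K^\circ)\geq(C_0e)^{-e}$.

\item[(Q5)] (Pl\"unnecke; see \cite[Chapter 6]{TV}.) If $E,F$ are finite nonempty subsets of an abelian group and $|E+F|\leq\lambda|E|$, then the $N$-fold sumset of $F$ has at most $\lambda^N|E|$ elements.

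\item[(Q6)] (Pr\'ekopa--Leindler; see \cite[Chapter 3]{TV}.) Let $0<\tau<1$. If nonnegative measurable functions on $\RR^e$ satisfy $h((1-\tau)\rho+\tau\rho')\geq f(\rho)^{1-\tau}g(\rho')^\tau$ for all $\rho,\rho'$, then $\int h\geq(\int f)^{1-\tau}(\int g)^\tau$.
\end{enumerate}

\section{Bounds on the multidegrees of syzygies}

\subsection{The main results}

\begin{thm}\label{thm: main}
For each $p\geq0$ there is a constant $c_p$ with the following property. Let $X$ be a smooth projective toric variety with $n$ invariant prime divisors, and let $\alpha\in\Pic(X)$ have margin $t\geq c_p(\log n)^{150}$. Then $\alpha$ satisfies $N_0$ over every field, and $N_p$ in characteristic zero.
\end{thm}

Nefness can be tested on invariant curves, so we obtain:

\begin{cor}\label{cor: edges}
Suppose that $|D_i\cdot C|\leq a$ for all $i$ and all invariant curves $C$. The conclusions of Theorem \ref{thm: main} hold whenever $\alpha$ is ample and all edges of $P(\alpha)$ have lattice length at least $c_p\,a(\log n)^{150}$. In particular they hold for the $e$th multiple of any ample class, for all $e\geq c_p\,a(\log n)^{150}$.
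\end{cor}

We deduce Theorem \ref{thm: main} from the next result, whose proof occupies \S 4 and \S 5.

\begin{thm}\label{thm: random}
Let $0<\varepsilon,\sigma\leq1/2$, and let $\alpha\in\Lambda$ have margin
\[t\geq C_1\varepsilon^{-3}(\log n)^{148}\log^2(n/\sigma).\]
From a finite set of factors, keep each factor independently with its own probability. Suppose that the expected exponent vector of the kept set is $(1+\varepsilon)z$ for some $z\in P(\alpha)$. Then the kept set contains a block with probability at least $1-\sigma$.
\end{thm}

\subsection{Filling cycles}
Fix $i\geq0$ and put $m=(i+3)^2$. Let $\cK$ be a nonempty finite simplicial complex on a vertex set $V$, all of whose facets have $i+3$ vertices. Given subcomplexes $\cK_1,\ldots,\cK_m$, call $W\subseteq V\times[m]$ \emph{admissible} if $\{Y\mid(Y,s)\in W\}\in\cK_s$ for every $s$.

Define a complex $\cA(\cK_1,\ldots,\cK_m)$ as follows. Its vertices are the admissible sets with $m+1$ elements, together with the admissible \emph{columns} $\{Y\}\times[m]$. Its faces are the collections of pairwise disjoint vertices whose union is admissible. The construction preserves unions and intersections in each argument.

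\begin{lem}\label{lem: acyclic}
We have $\widetilde H_i(\cA(\cK,\ldots,\cK))=0$.
\end{lem}

\begin{proof}
Let each argument be either $\cK$ or the full simplex on a (possibly empty) face of $\cK$, and suppose that $g$ of these faces are not facets. We prove that $\widetilde H_j=0$ for $j\leq i-g$, by induction on the number of arguments of the first kind. We may assume $g\leq i+1$.

If there is no such argument, the admissible sets are the subsets of one set of size
\[\nu\geq(i+3)(m-i-1)\geq(i+1)(m+2)+m+1.\]
Filter the augmented chain complex by the number $l$ of columns in a face. The graded pieces are sums of augmented chain complexes of $M^{m+1}_{\nu-lm}$, shifted by $l$. By (Q1) they have no homology in degrees at most $i$.

Otherwise, write one argument $\cK$ as the union of its facets. This covers our complex by subcomplexes with no homology in degrees at most $i-g$. An intersection of two or more facets is not a facet, so the multiple intersections have no homology in degrees at most $i-g-1$. The Mayer--Vietoris spectral sequence completes the induction.
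\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\Omega$ have degree $\ell\alpha$ with $\ell\geq2$. Keep each factor with probability $3/(2\ell)$. Theorem \ref{thm: random} with $\varepsilon=\sigma=1/2$ shows that $\Omega$ contains a block. By induction $\Omega$ is a disjoint union of $\ell$ blocks, which is property $N_0$.

Now let $p\geq1$. By Lemma \ref{lem: tor}, it suffices to prove
\begin{equation}\label{eq: goal}
\widetilde H_i(\cK(\Omega))=0\quad\text{for }0\leq i\leq\min\{p-1,\ell-3\}.
\end{equation}
Put $\phi(N)=2^{(p+2)^3N^p}$, $\nu_0=1$ and $\nu_j=\phi((j+1)\nu_{j-1})$. Choose $c_p$ so that Theorem \ref{thm: random} applies with $\sigma=1/(2\nu_p)$ and any $\varepsilon\in[(p+2)^{-2},1/2]$.

We first treat small cycles. Let $i$ be as in \eqref{eq: goal}, and let $Z$ be an $i$-cycle on at most $N$ vertices, where $\phi(N)\leq\nu_p$. We claim that $Z$ bounds a chain on at most $\phi(N)$ vertices. By the first paragraph, each simplex of $Z$ extends to a face with $i+3$ vertices. Let $\cK$ be generated by one such face for each simplex. The complex $\cA=\cA(\cK,\ldots,\cK)$ has at most $\phi(N)$ vertices, and its columns span a copy of $\cK$.

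Choose $\chi:\Omega\to[m]$ uniformly at random. For a vertex $W$ of $\cA$, set
\[\Omega_W=\bigcup_{(Y,s)\in W}\bigl(Y\cap\chi^{-1}(s)\bigr).\]
The column over $Y$ gives $\Omega_W=Y$. If $|W|=m+1$, the factors belong to $\Omega_W$ independently, and the expected exponent vector lies in $(1+1/m)P(\alpha)$. By Theorem \ref{thm: random}, there is a $\chi$ for which every $\Omega_W$ contains a block. The vertices of a face of $\cA$ give disjoint sets $\Omega_W$. Choosing a block in each $\Omega_W$ therefore defines a simplicial map $\cA\to\cK(\Omega)$ that extends the inclusion of $\cK$. The claim follows from Lemma \ref{lem: acyclic}.

Finally, fix $i$ as in \eqref{eq: goal}, and let $\Delta$ be the full simplex on the vertices of $\cK(\Omega)$. We construct a map $\pi$ of augmented chain complexes from the $(i+1)$-skeleton of $\Delta$ to $\cK(\Omega)$, which sends each $j$-simplex to a chain on at most $\nu_j$ vertices. On $\cK(\Omega)$ it is the identity. For any other $j$-simplex $F$, the cycle $\pi(\partial F)$ has at most $(j+1)\nu_{j-1}$ vertices, and we let $\pi(F)$ be a filling given by the claim. Every $i$-cycle $Z$ of $\cK(\Omega)$ equals $\partial Z'$ for a chain $Z'$ of $\Delta$. Then $Z=\partial\pi(Z')$, which proves \eqref{eq: goal}.
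\end{proof}

\section{Averages over the vertices}

In this section $\alpha\in\Lambda_\RR$ has margin $t\geq\max\{4,\log n\}$, $z\in P(\alpha)$ and $J=\supp z$. The set $J$ contains a member of $\cB$. We may therefore define a norm on $\Lambda_\RR$ and its dual by
\[\|\delta\|_z=\min\Bigl\{\max_{j\in J}|h_j|/z_j\ \Big|\ h\in\RR^J,\ \deg h=\delta\Bigr\},\qquad\|\theta\|_z^*=\sum_jz_j|\theta(a_j)|.\]
For $B\in\cB$ and $j\in J$, put
\[m_{ij}(B)=(a_i^B)_j,\qquad w_j(B)=v_j^B+z_j,\qquad Q_j(B)=\frac{1}{w_j(B)}\sum_iz_i\,m_{ij}(B)^2.\]

\subsection{A second moment estimate}
The weights in the next proof are the Wachspress coordinates of $z$ \cite{Wa}. Their relation to symmetric weights on edges is known from work of Izmestiev \cite{Iz} and Winter \cite{Wi}. We derive what we need directly.

\begin{lem}\label{lem: energy}
There is a probability distribution on $\{B\in\cB\mid B\subseteq J\}$ such that, for all $j\in J$,
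\[\EE\,v_j^B\leq2z_j\qquad\text{and}\qquad\EE\,Q_j(B)\leq C_2\,z_j\frac{\log n}{t}.\]
\end{lem}

\begin{proof}
Begin with the distribution $\pi(B)$ proportional to $\prod_{j\in B}z_j$. For $i\notin B$, there is an edge of $P(\alpha)$ leaving $v^B$ in the primitive direction $e_i-a_i^B$. It ends at a vertex $v^{B'}$, where $B'=B\cup\{i\}\setminus\{i'\}$. Its lattice length is $\lambda=v_i^{B'}\geq t$. Comparing coordinates outside $B$ gives
\[z-v^B=\sum_{i\notin B}\frac{z_i}{\lambda}\,(v^{B'}-v^B),\]
where $B'$ and $\lambda$ depend on $(B,i)$. The weight $\pi(B)z_i/\lambda=\pi(B')z_{i'}/\lambda$ does not depend on the orientation of the edge. Hence, for every function $f$ on $\cB$,
\begin{equation}\label{eq: dirichlet}
\EE_\pi\bigl[(v_j^B-z_j)f(B)\bigr]=\frac12\,\EE_\pi\sum_{i\notin B}\frac{z_i}{\lambda}\,(v_j^{B'}-v_j^B)\bigl(f(B')-f(B)\bigr).
\end{equation}
Taking $f=1$ gives $\EE_\pi v^B=z$. By Markov's inequality, the event $G$ that $v^B\leq2nz$ has probability at least $1/2$.

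Fix $j\in J$ and take $f=\log\min\{w_j/z_j,\,4n+2\}$. The left side of \eqref{eq: dirichlet} is at most $z_j\log(4n+2)$, and every term on the right is nonnegative. Suppose that $B\in G$, and abbreviate $w=w_j(B)$ and $w'=w_j(B')=w-\lambda m_{ij}$. Note that $2w\leq(4n+2)z_j$. If $w'\leq2w$, the $i$th term is at least
\[\frac{z_i}{\lambda}\cdot\frac{(w'-w)^2}{2w}\geq\frac{t\,z_im_{ij}^2}{2w}.\]
If $w'>2w$, it is at least $z_i|m_{ij}|\log2$, and by \eqref{eq: margin} the same lower bound holds. The indices $i\in B$ contribute at most $z_j/t$ to $Q_j$. Thus
\[\EE_\pi[1_GQ_j]\leq\bigl(4\log(4n+2)+1\bigr)z_j/t,\]
and conditioning $\pi$ on $G$ gives the required distribution.
\end{proof}

\subsection{Sampling}
The passage from random signs to random samples below follows Talagrand \cite{Ta}.

\begin{lem}\label{lem: sample}
Keep factors independently, with expected exponent vector $z$, and let $c$ be the exponent vector of the kept set. For $\eta>0$, the following hold with probability at least $1-n^{C_3}e^{-\eta\sqrt t/4}$:
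\begin{enumerate}
\item $\|\deg c-\alpha\|_z\leq2\eta$;
\item $\bigl|\sum_jc_j|\theta(a_j)|-\|\theta\|_z^*\bigr|\leq2\eta\|\theta\|_z^*$ for all $\theta$;
\item $\EE_\epsilon\|\sum_{j\in\supp c}\epsilon_ja_j\|_z\leq\eta$, where the $\epsilon_j$ are random signs.
\end{enumerate}
\end{lem}

\begin{proof}
Using Lemma \ref{lem: energy}, set $\bar m_{ij}=\EE\,m_{ij}(B)$. Then $a_i=\sum_{j\in J}\bar m_{ij}a_j$. By \eqref{eq: margin} and the Cauchy--Schwarz inequality,
\[|\bar m_{ij}|\leq2z_j/t,\qquad\sum_iz_i\bar m_{ij}^2\leq\EE w_j\cdot\EE Q_j\leq3C_2z_j^2\frac{\log n}{t}.\]
Let $\xi_\omega$ indicate that the factor $\omega$, with label $x_{i(\omega)}$, is kept. Put
\[U=\Bigl\|\sum_\omega\epsilon_\omega\xi_\omega a_{i(\omega)}\Bigr\|_z\leq\max_{j\in J}\Bigl|\sum_\omega\epsilon_\omega\xi_\omega\bar m_{i(\omega)j}/z_j\Bigr|.\]
Since $\cosh s\leq1+s^2$ for $|s|\leq1$, we get $\EE e^{\sqrt t\,U}\leq2n\cdot n^{3C_2}$. By Jensen's inequality the same bound holds with $U$ replaced by the left side of (3). By (Q2) it also holds with $U$ replaced by $\Phi/4$, where
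\[\Phi=\sup_{\|\theta\|_z^*\leq1}\Bigl|\sum_j(c_j-z_j)\max\{\theta(a_j),0\}\Bigr|.\]
The inequality $\Phi\leq\eta$, used for $\theta$ and $-\theta$, implies (1) and (2). Now apply Markov's inequality.
\end{proof}

\subsection{The covering radius}

\begin{lem}\label{lem: cover}
Suppose that $z_j\geq1/2$ for all $j\in J$. Let $L=\{h\in\ZZ^J\mid\deg h=0\}$ and $K=\{h\in L_\RR\mid|h_j|\leq z_j\text{ for all }j\}$. Then $C_4(\log n)^4K+L=L_\RR$.
\end{lem}

\begin{proof}
The main point is the count
\begin{equation}\label{eq: count}
|sK^\circ\cap L^*|\leq n^{O(s)}\quad\text{for all }s>0.
\end{equation}
By Lemma \ref{lem: energy}, $\EE(w_j+Q_j)=O(z_j)$ for all $j\in J$. By Carath\'eodory's theorem, this remains true for a distribution supported on a fixed list of at most $n+1$ sets $B$.

Let $g\in sK^\circ\cap L^*$. By the Hahn--Banach theorem, $g$ is the restriction to $L$ of some $\bar g\in\RR^J$ with $\sum z_j|\bar g_j|\leq s$. Some $B$ on the list satisfies
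\[\sum_j|\bar g_j|\bigl(w_j(B)+Q_j(B)\bigr)=O(s).\]
The vectors $e_i-a_i^B$, for $i\in J\setminus B$, form a basis of $L$. So $g$ is determined by the integers
\[g_i=\bar g_i-\sum_{j\in B}\bar g_jm_{ij},\qquad i\in J\setminus B.\]
A real number $\rho$ can be rounded at random to an adjacent integer with mean $\rho$, mean absolute value $|\rho|$, and variance at most $|\rho|$. In this way, and independently, round $\bar g_i$ to $\kappa_i$ for $i\in J\setminus B$, and $\bar g_jw_j$ to $\kappa_j$ for $j\in B$. Put $\hat g_i=\kappa_i-\sum_{j\in B}\kappa_jm_{ij}/w_j$. Since $2z_i\geq1$,
\[\EE\sum_{j\in J}|\kappa_j|=O(s),\qquad\EE\sum_i(g_i-\hat g_i)^2\leq2s+2\sum_{j\in B}|\bar g_j|Q_j=O(s).\]
Fix an outcome for which both sums are $O(s)$. If $g_i'$ is the integer nearest to $\hat g_i$ (ties being rounded down), then $|g_i-g_i'|\leq4(g_i-\hat g_i)^2$. Thus $g$ is determined by $B$ and by the two integer vectors $\kappa$ and $g-g'$, each of $\ell_1$-norm $O(s)$. This leaves at most $(n+1)(2n+1)^{O(s)}$ possibilities. If $s$ is below an absolute constant, both vectors vanish and $g=0$. This proves \eqref{eq: count}.

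Let $\Pi$ be the projection onto a subspace $W$ of dimension $e\geq1$ spanned by vectors of $L^*$. Some translate of $\frac s2K^\circ\cap W$ in $W$ contains at least the average number of lattice points, and their differences lie in $sK^\circ$. Taking $s=e/\log n$ in \eqref{eq: count}, we find
\[\frac{\vol(K^\circ\cap W)}{\det(L^*\cap W)}\leq(2/s)^en^{O(s)}\leq\Bigl(\frac{O(\log n)}{e}\Bigr)^e.\]
The body $\Pi K$ is polar to $K^\circ\cap W$, and $\Pi L$ is dual to $L^*\cap W$. By (Q4), $\det(\Pi L)/\vol(\Pi K)\leq O(\log n)^e$. The lemma now follows from (Q3).
\end{proof}

\section{Exact subset sums}

\subsection{From coverings to exact solutions}
The next theorem makes no reference to toric varieties. Its point is that the number of batches is only a power of $\log n$ and of the covering radius, however large the rank of the lattice.

\begin{thm}\label{thm: exact}
Let $b\geq C_5\log n$ be an integer and $q=b^5$. Let $\Lambda$ be a lattice, with a norm $\|\cdot\|$ on $\Lambda_\RR$. Let $I=I_1\sqcup\cdots\sqcup I_{2q}$, where each batch $I_s$ has at most $n$ elements. For $j\in I$ let $a_j\in\Lambda$ and let $c_j$ be a positive integer. For $h\in\RR^I$ write $\deg h=\sum h_ja_j$ and $|h|=\max|h_j|/c_j$. Assume that, for every $s$:
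\begin{enumerate}
\item[(a)] the $a_j$ with $j\in I_s$ generate $\Lambda$, and $\frac12\|\theta\|^*\leq\sum_{j\in I_s}c_j|\theta(a_j)|\leq2\|\theta\|^*$ for all $\theta$;
\item[(b)] each vector of degree $0$ in $\RR^{I_s}$ is congruent modulo $\ZZ^{I_s}$ to a vector $h$ of degree $0$ with $|h|\leq b$;
\item[(c)] $\EE\|\sum_{j\in I_s}\epsilon_ja_j\|\leq b^{-16}$.
\end{enumerate}
Then every $\delta\in\Lambda$ with $\|\delta-\frac12\deg c\|\leq1$ equals $\deg y$ for some $y\in\ZZ^I$ with $0\leq y\leq c$.
\end{thm}

Using Pl\"unnecke's inequality to fill a group one batch at a time goes back to Alon, Linial and Meshulam \cite{ALM}, who worked in finite vector spaces. A different, Fourier-analytic, criterion for exact solutions is due to Kuperberg, Lovett and Peled \cite{KLP}. We need the following version of the growth step. All tori and their cosets carry Haar probability measure, denoted $\vol$.

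\begin{lem}\label{lem: growth}
Let $L$ be a lattice and $K\subset L_\RR$ a symmetric convex body with $K+L=L_\RR$. For every open $E\subseteq L_\RR/L$ and every integer $N\geq2$,
\[\vol\bigl(E+\tfrac2NK\bigr)\geq\vol(E)^{1-1/N}.\]
\end{lem}

\begin{proof}
Let $G=\frac1ML/L$, and let $F\subseteq G$ be the image of $\frac2NK\cap\frac1ML$. For large $M$, each point of $K\cap\frac1ML$ is a sum of $N$ nearly equal points of $\frac2NK\cap\frac1ML$. So the $N$-fold sumset of $F$ is $G$. For compact $E'\subseteq E$, (Q5) gives
\[|(E'\cap G)+F|\geq|E'\cap G|^{1-1/N}|G|^{1/N}.\]
Letting $M\to\infty$ yields $\vol(E'+\frac2NK)\geq\vol(\operatorname{int}E')^{1-1/N}$. Now let $E'$ exhaust $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: exact}]
We construct two families of paths in $\RR^I$ that start near $0$. The endpoints of each family fill more than half of the same coset of a subtorus of $\RR^I/\ZZ^I$. The vector $y$ will be the difference of two endpoints.

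Take $C_5$ large, and put $\gamma=b^{-2}$ and $\tau=b^{-4}$. Write $h^s$ for the part of $h$ in $\RR^{I_s}$. For $h\in\RR^{I_s}$ set
\[[h]=\sup_{\|\theta\|^*\leq1}\sum_j|h_j|\,|\theta(a_j)|.\]
By (a), $\|\deg h\|\leq[h]\leq2|h|$. By (a) and duality, every $\zeta\in\Lambda_\RR$ is the degree of some $h\in\RR^{I_s}$ with $|h|\leq2\|\zeta\|$. If $\xi\in[-3,3]^{I_s}$ has independent coordinates, then (c), (Q2) and Markov's inequality show that each of
\begin{equation}\label{eq: conc}
\|\deg(\xi-\EE\xi)\|\leq\gamma^2,\qquad[\xi]\leq[\EE\xi]+\gamma^2\ \ (\text{if }\xi\geq0)
\end{equation}
fails with probability at most $12b^{-12}\leq b^{-11}$.

\medskip
\emph{Step 1: cells.} For $\beta\in(0,1)$, the \emph{$\beta$-cells} are the integer translates of $(\beta-1,\beta]$. The cell of a real number $e$ contains one integer, $\lceil e-\beta\rceil$. The \emph{offset} of $e$ is its position relative to the midpoint of the cell:
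\[\rho=e-\lceil e-\beta\rceil-\beta+\tfrac12.\]
The \emph{standard cells} are those with $\beta=1/2$. To define the \emph{random cells}, put $\gamma_j=\gamma$ if $c_j=1$, and $\gamma_j=\gamma^2$ otherwise. Independently for each $j$, choose a uniform point of $[0,1]$, and let $\beta_j$ be the nearest point of $[\gamma_j,1-\gamma_j]$. For a fixed $e$, the offset of $e$ in its $\beta_j$-cell satisfies
\begin{equation}\label{eq: bias}
\EE\rho=0\ \text{ if }\operatorname{dist}(e,\ZZ)>\gamma_j,\qquad|\EE\rho|\leq\gamma_j\ \text{ always}.
\end{equation}

On $[-\frac12,\frac12]$ let $\varphi(\rho)=\gamma^{-1}\max\{|\rho|-\frac12+3\gamma,\,0\}$. This function is convex, takes values in $[0,3]$, has mean $9\gamma$, and is at least $1$ when $|\rho|\geq\frac12-2\gamma$. We apply it to vectors coordinatewise. An offset vector $\rho\in(-\frac12,\frac12)^{I_s}$ is \emph{good} if
\[\|\deg\rho\|<25\gamma^2\qquad\text{and, for standard cells only,}\qquad[\varphi(\rho)]<20\gamma.\]
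The good offsets form an open convex set. By \eqref{eq: conc} its volume is at least $1-2b^{-11}$.

\medskip
\emph{Step 2: paths.} At time $s$, for $0\leq s\leq q$, we use standard cells on $I_{s+1},\ldots,I_q$ and random cells on all other batches. A point of $\RR^I$ is \emph{good at time $s$} if its offset is good on every batch. Put
\[\delta_s=\tfrac12\deg c^s+\tfrac1{2q}\bigl(\delta-\tfrac12\deg c\bigr),\qquad\text{so that}\quad\sum_{s=1}^{2q}\delta_s=\delta.\]
A \emph{forward path} is a sequence $e(0),e(1),\ldots$ in $\RR^I$, with $e(s)$ good at time $s$, such that:
\begin{itemize}
\item $\deg e(0)=0$ and $|e(0)|<\gamma^4$;
\item $\deg(e(s)-e(s-1))=\delta_s$ and $|e(s)^s-e(s-1)^s-\frac12c^s|<\gamma$;
\item outside $I_s$, the points $e(s)$ and $e(s-1)$ lie in the same cells.
\end{itemize}

Let $\TT$ be the kernel of $\deg:\RR^I/\ZZ^I\to\Lambda_\RR/\Lambda$, and define $\TT_s$ in the same way for $I_s$. By (a), each of these groups is the image of the real vectors of degree $0$, and so is a torus. Also by (a), every coset of $\TT$ projects onto the torus of coordinates outside $I_s$, with fibers that are cosets of $\TT_s$. In particular, cell boundaries have measure zero in each coset of $\TT$.

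Let $E_s$ be the image modulo $\ZZ^I$ of the set of endpoints of forward paths with $s$ steps. It is an open subset of the coset of $\TT$ of degree $\delta_1+\cdots+\delta_s$.

\medskip
\emph{Step 3: the initial set.} The offset of $0$ in a random cell is $\frac12-\beta_j$, which has mean zero. By \eqref{eq: conc}, except with probability $qb^{-11}$, the degree of the offset of $0$ has norm at most $\gamma^2$ on every batch. Assume this.

Let $|e|<\gamma^4$, with $e$ on no cell boundary. If $c_j\leq\gamma^{-2}$, then $|e_j|<\gamma^2$, so $e_j$ lies in the cell of $0$. For all other $j$ we have $1<\gamma^2c_j$. Thus the offsets of $e$ and $0$ differ by at most $\gamma^2$ in the norm $|\cdot|$, and $|\varphi(\rho)|\leq3\gamma^2$ for the offset $\rho$ of $e$ on a standard batch. Hence $e$ is good at time $0$.

Every point of $\TT$ has a representative $e$ of degree $0$ with $|e|\leq5q$. Indeed, choose its coordinates outside $I_1$ in $[-\frac12,\frac12]$, cancel their degree by some $h\in\RR^{I_1}$ with $|h|\leq4q$, and apply (b) to what remains. Put $M=6q\gamma^{-4}=6b^{13}$. Dividing by $M$, we see that the translates of $E_0$ by the $M$-torsion points cover $\TT$ up to a null set. Therefore
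\begin{equation}\label{eq: start}
\vol(E_0)\geq(6b^{13})^{-2qn}.
\end{equation}

\medskip
\emph{Step 4: growth.} Define $E_s'$ like $E_s$, but without requiring the offset of $e(s)$ on $I_s$ to be good. Let $\cC$ be the product of the sets of good offsets on the batches other than $I_s$. It is convex, and $\vol(\cC)\geq1-4b^{-6}$. For $\rho\in\cC$, let $f(\rho)$ and $f'(\rho)$ be the measures of the fibers of $E_{s-1}$ and $E_s'$ over $\rho$.

Fix $\rho,\rho'\in\cC$. Choose $h\in\RR^{I_s}$ with
\[\deg h=\delta_s-\tfrac12\deg c^s-\tau\deg(\rho'-\rho),\qquad|h|\leq2\Bigl(\frac1{2q}+\tau\cdot2q\cdot50\gamma^2\Bigr)\leq201b^{-3}.\]
Let $\kappa\in\RR^{I_s}$ be any vector of degree $0$ with $|\kappa|\leq2\tau b=2b^{-3}$. Since $203b^{-3}<\gamma$, a path of $s-1$ steps that ends over $\rho$ can be continued by the step
\[\tau(\rho'-\rho)+\tfrac12c^s+h+\kappa\]
to a point of $E_s'$. By (b) and Lemma \ref{lem: growth}, applied in $\TT_s$ with $N=1/\tau$,
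\[f'\bigl((1-\tau)\rho+\tau\rho'\bigr)\geq f(\rho)^{1-\tau}.\]
Applying (Q6) with $g$ the indicator function of $\cC$, we obtain
\begin{equation}\label{eq: step}
\vol(E_s')\geq\vol(E_{s-1})^{1-\tau}\vol(\cC)^\tau.
\end{equation}

\medskip
\emph{Step 5: the loss from changing cells.} The set $E_s'$ does not depend on the $\beta_j$ with $j\in I_s$. Condition on the other $\beta_j$, and fix a point of $E_s'$ and a path leading to it. On $I_s$, let $\rho^-$ be the standard offset of $e(s-1)$ and $\rho^+$ the random offset of $e(s)$.

If $c_j=1$ and $e(s)_j$ is within $\gamma$ of an integer, then $|\rho_j^-|\geq\frac12-2\gamma$. So \eqref{eq: bias} gives $|\EE\rho_j^+|\leq\gamma\varphi(\rho_j^-)+\gamma^2$ for all $j\in I_s$. As $\rho^-$ is good,
\[\|\deg\EE\rho^+\|\leq20\gamma^2+2\gamma^2.\]
By \eqref{eq: conc}, $\|\deg\rho^+\|<25\gamma^2$ except with probability $b^{-11}$. By Fubini's theorem and Markov's inequality,
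\begin{equation}\label{eq: loss}
\vol(E_s)\geq(1-b^{-5})\vol(E_s')
\end{equation}
except with probability $b^{-6}$.

Thus, with probability at least $1-2/b$, we have \eqref{eq: start} and all $q$ inequalities \eqref{eq: loss}. In that case \eqref{eq: step} shows that $\lambda_s=-\log\vol(E_s)$ satisfies $\lambda_s\leq(1-\tau)\lambda_{s-1}+3b^{-5}$. Since $\tau q=b\geq C_5\log n$,
\[\lambda_q\leq e^{-b}\cdot2qn\log(6b^{13})+3/b<\log2.\]
So $\vol(E_q)>1/2$.

\medskip
\emph{Step 6: the paths meet.} Define \emph{backward paths} $e'(0),\ldots,e'(q)$ with the same random cells, exchanging $I_s$ with $I_{q+s}$ and replacing $\delta_s$ and $\frac12c^s$ by $-\delta_{q+s}$ and $-\frac12c^{q+s}$. Steps 3--5 apply unchanged. For some choice of the $\beta_j$, both sets of endpoints have measure greater than $1/2$. They lie in the same coset of $\TT$, because $\delta\in\Lambda$. Hence there are paths with
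\[y=e(q)-e'(q)\in\ZZ^I,\qquad\deg y=\delta.\]

It remains to check that $0\leq y_j\leq c_j$. We do so for $j\in I_s$ with $s\leq q$, the other case being symmetric. If $c_j>\gamma^{-2}$, then
\[|y_j-c_j/2|\leq(\gamma+2\gamma^4)c_j+3<c_j/2.\]
Suppose that $c_j\leq\gamma^{-2}$. Then $e'(q)_j$ is in the random cell of $0$, and $e(q)_j$ is in the random cell of $e(s)_j$. So $y_j=\lceil e(s)_j-\beta_j\rceil$. Moreover $|e(s-1)_j|<\frac12$. If $c_j\geq2$, it follows that $0<e(s)_j<c_j$, and so $0\leq y_j\leq c_j$. If $c_j=1$, then $-\gamma<e(s)_j<1+\gamma$ and $\gamma\leq\beta_j\leq1-\gamma$, and so $y_j\in\{0,1\}$.
\end{proof}

\subsection{Random monomials}

\begin{proof}[Proof of Theorem \ref{thm: random}]
Let $b$ be the least integer that is at least $C_5\log n$ and at least $2C_4(\log n)^4$. Put $q=b^5$ and $\eta=\varepsilon b^{-16}$. Distribute the kept factors independently among batches $0,1,\ldots,2q$, so that the exponent vectors $c^s$ of the batches satisfy
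\[\EE c^0=(1-\varepsilon)z,\qquad\EE c^s=\hat z:=(\varepsilon/q)z\quad(1\leq s\leq2q).\]
Each batch, considered on its own, is an independent sample of the factors. The classes $(1-\varepsilon)\alpha$ and $\hat\alpha=(\varepsilon/q)\alpha$ have margin $\varepsilon t/q$, which exceeds $\max\{4,\log n\}$. So the conclusions of Lemma \ref{lem: sample} hold for all batches, except with probability
\[(2q+1)\,n^{C_3}\exp\bigl(-\tfrac14\eta\sqrt{\varepsilon t/q}\bigr).\]
This is at most $\sigma$ if $C_1$ is large, because $\eta^2\varepsilon/q=\varepsilon^3b^{-37}$ and $b=O(\log^4n)$. Assume that those conclusions hold.

We apply Theorem \ref{thm: exact} with $I_s$ a copy of $\supp c^s$ and with the norm $\|\cdot\|=\|\cdot\|_{\hat z}$. Lemma \ref{lem: sample} gives (c) and the inequalities in (a). It also gives $\|\deg c^s-\hat\alpha\|\leq2\eta$. By duality, there is then a point $z'\in P(\hat\alpha)$ with
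\[|z_j'-c_j^s|\leq4\eta c_j^s\leq\tfrac12c_j^s\quad\text{for all }j.\]
Hence $\supp c^s=\supp z'$ contains a member of $\cB$, which completes (a). The nonzero coordinates of $z'$ are at least $1/2$, so Lemma \ref{lem: cover} applied to $z'$ gives (b).

Finally, let $\delta=\alpha-\deg c^0\in\Lambda$. Then
\[\delta-\frac12\sum_{s=1}^{2q}\deg c^s=\bigl((1-\varepsilon)\alpha-\deg c^0\bigr)+\frac12\sum_{s=1}^{2q}(\hat\alpha-\deg c^s)\]
has norm at most $2\eta q/\varepsilon+2\eta q\leq1$. Theorem \ref{thm: exact} provides factors from batches $1,\ldots,2q$ of total degree $\delta$. Together with batch $0$ they form a block.
\end{proof}

\section{Illustrative examples}

We close with two examples concerning the margin.

\begin{ex}
By Cramer's rule, the numbers $m_{ij}(B)$ are, up to sign, maximal minors of the matrix $(a_1\cdots a_n)$ whose columns differ from a member of $\cB$ in at most one place. Suppose that these minors are at most $a$ in absolute value. No condition is placed on the other minors. If $\alpha\in\Lambda$ is ample, then $v_j^B\geq1$ for $j\in B$, so $e\alpha$ has margin $e/a$ by \eqref{eq: margin}. In characteristic zero, $e\alpha$ therefore satisfies $N_p$ for $e\geq c_p\,a(\log n)^{150}$. For fixed $p$ and $a$ and large $d$, this improves on $d-1+p$ whenever $n\leq\exp(d^{1/151})$.
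\end{ex}

In Theorem \ref{thm: random}, the margin cannot be replaced by the length of the shortest edge.

\begin{ex}
Let $N>2\ell$. The equations
\[y_1+\cdots+y_N=\ell,\qquad y_i'+y_i''=\ell+Ny_i\quad(1\leq i\leq N)\]
in $n=3N$ nonnegative variables define the polytope of an ample class on a $\PP^{N-1}$-bundle over $(\PP^1)^N$. Its edges have length at least $\ell$, and it contains the point $z$ with $z_i=\ell/N$, $z_i'=2\ell$ and $z_i''=0$. A sample with mean $\frac32z$ may be chosen to have exactly $3\ell$ factors $x_i'$ and no factors $x_i''$, for each $i$. It never contains a block, since a block has some $y_i\geq1$, and then $y_i'+y_i''>3\ell$.

These polytopes are normal. So the example does not show that the factor $a$ in Corollary \ref{cor: edges} is necessary, but it does show that independent sampling cannot remove it.
\end{ex}

\begin{thebibliography}{SVW}

\bibitem[ALM]{ALM} N. Alon, N. Linial, R. Meshulam, Additive bases of vector spaces over prime fields, J. Combin. Theory Ser. A 57 (1991).

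\bibitem[At]{At} C. A. Athanasiadis, Decompositions and connectivity of matching and chessboard complexes, Discrete Comput. Geom. 31 (2004).

\bibitem[BM]{BM} J. Bourgain, V. D. Milman, New volume ratio properties for convex symmetric bodies in $\RR^n$, Invent. Math. 88 (1987).

\bibitem[BCR]{BCR} W. Bruns, A. Conca, T. R\"omer, Koszul homology and syzygies of Veronese subalgebras, Math. Ann. 351 (2011).

\bibitem[BGT]{BGT} W. Bruns, J. Gubeladze, N. V. Trung, Normal polytopes, triangulations, and Koszul algebras, J. Reine Angew. Math. 485 (1997).

\bibitem[CLS]{CLS} D. Cox, J. Little, H. Schenck, \emph{Toric Varieties}, Amer. Math. Soc., 2011.

\bibitem[CLL]{CLL} J. Curtis, T. Le, C. Lowen, On smooth combinatorial products of simplices, arXiv:2609.25181.

\bibitem[EW]{EW} G. Ewald, U. Wessels, On the ampleness of invertible sheaves in complete projective toric varieties, Results Math. 19 (1991).

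\bibitem[Gr]{Gr} M. Green, Koszul cohomology and the geometry of projective varieties II, J. Differential Geom. 20 (1984).

\bibitem[Gu]{Gu} J. Gubeladze, Convex normality of rational polytopes with long edges, Adv. Math. 230 (2012).

\bibitem[HSS]{HSS} M. Hering, H. Schenck, G. G. Smith, Syzygies, multigraded regularity and toric varieties, Compos. Math. 142 (2006).

\bibitem[Iz]{Iz} I. Izmestiev, The Colin de Verdi\`ere number and graphs of polytopes, Israel J. Math. 178 (2010).

\bibitem[KLP]{KLP} G. Kuperberg, S. Lovett, R. Peled, Probabilistic existence of regular combinatorial structures, Geom. Funct. Anal. 27 (2017).

\bibitem[LT]{LT} M. Ledoux, M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.

\bibitem[MS]{MS} D. Maclagan, G. G. Smith, Multigraded Castelnuovo--Mumford regularity, J. Reine Angew. Math. 571 (2004).

\bibitem[O]{O} T. Oda, Problems on Minkowski sums of convex lattice polytopes, arXiv:0812.1418.

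\bibitem[Od3]{Od3} \emph{Oda's conjecture in dimension 3}, preprint, arXiv:2612.15257.

\bibitem[Og]{Og} S. Ogata, Quadratic generation of ideals defining nonsingular toric 3-folds, arXiv:2608.19577.

\bibitem[RR]{RR} V. Reis, T. Rothvoss, The subspace flatness conjecture and faster integer programming, Proc. 64th IEEE FOCS (2023).

\bibitem[SVW]{SVW} J. Sidman, A. Van Tuyl, H. Wang, Multigraded regularity: coarsenings and resolutions, J. Algebra 301 (2006).

\bibitem[Sm3]{Sm3} \emph{Smooth 3-polytopes}, preprint, arXiv:2612.37894.

\bibitem[St]{St} B. Sturmfels, Equations defining toric varieties, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem[Ta]{Ta} M. Talagrand, Embedding subspaces of $L_1$ into $\ell_1^N$, Proc. Amer. Math. Soc. 108 (1990).

\bibitem[TV]{TV} T. Tao, V. Vu, \emph{Additive Combinatorics}, Cambridge Univ. Press, 2006.

\bibitem[Wa]{Wa} J. Warren, Barycentric coordinates for convex polytopes, Adv. Comput. Math. 6 (1996).

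\bibitem[Wi]{Wi} M. Winter, Rigidity, tensegrity, and reconstruction of polytopes under metric constraints, Int. Math. Res. Not. (2024).

\end{thebibliography}

\end{document}
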